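\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ndi}{\mathrm{d}}
\newcommand{\di}{\,\ndi}
\newcommand{\dist}{\varrho}
\newcommand{\Sz}{\mathcal{S}}
\newcommand{\FIO}{\mathcal{F}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The wave equation on contact manifolds]{Sharp $L^p$ estimates for the wave equation\\ on contact manifolds and on solvable\\ extensions of M\'etivier groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35L05, 35H20, 42B15, 53C17, 22E30}
\keywords{Wave equation, sub-Laplacian, contact manifold, solvable group, Hardy space, local smoothing}

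\begin{abstract}
Let $L$ be a sub-Laplacian on a compact contact manifold of dimension $d$, or more generally on a compact manifold or stratified group with fat horizontal distribution. We prove that the wave propagator $e^{it\sqrt L}$ loses at most $(d-1)|1/p-1/2|$ horizontal derivatives in $L^p$ for $1<p<\infty$, together with the corresponding $H^1\to L^1$ bound. This is the exponent of the Seeger--Sogge--Stein theorem for elliptic operators, and it is optimal. In the contact case we also prove local smoothing, with the optimal gain of almost $1/p$ derivatives, for $p\geq 2d/(d-2)$. As an application we obtain the sharp wave estimates on the solvable extensions $N\rtimes\RR$ of M\'etivier groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected manifold of dimension $d$, without boundary, with a smooth positive measure $\mu$. Let $HM$ be a sub-bundle of $TM$ of rank $q$, where $0<q<d$, carrying a smooth metric. The associated sub-Laplacian is
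\[
L=\sum_{j=1}^q X_j^*X_j ,
\]
where $X_1,\dots,X_q$ is any local orthonormal frame of $HM$.

The distribution $HM$ is called \emph{fat} if the matrix $(\langle\xi,[X_j,X_l]\rangle)_{j,l}$ is invertible for every nonzero covector $\xi$ annihilating $HM$. For $q=d-1$ this says that $HM$ is a contact structure. Quaternionic contact structures are examples of higher corank, and a stratified group with fat first layer is called a M\'etivier group.

We assume throughout that $HM$ is fat, and that either $M$ is compact, or $M$ is a M\'etivier group with its Haar measure and a left-invariant metric. Then $L$ is essentially self-adjoint and nonnegative on $L^2(M)$. Let $H^1(M)$ be the atomic Hardy space defined by $\mu$ and the Carnot--Carath\'eodory distance $\dist$. Our main theorem concerns the wave equation $(\partial_t^2+L)w=0$.

\begin{thm}\label{thm:main}
For every $T>0$, the operators $(1+t^2L)^{-\alpha/2}e^{it\sqrt L}$ with $|t|\leq T$ are uniformly bounded
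\begin{enumerate}[label=(\roman*)]
\item on $L^p(M)$, if $1<p<\infty$ and $\alpha\geq(d-1)|1/p-1/2|$;
\item from $H^1(M)$ to $L^1(M)$, if $\alpha\geq(d-1)/2$;
\item on $L^1(M)$ and on $L^\infty(M)$, if $\alpha>(d-1)/2$.
\end{enumerate}
\end{thm}

On contact manifolds, averaging in time gives back almost $1/p$ derivatives.

\begin{thm}\label{thm:smoothing}
Assume that $q=d-1$. Let $2d/(d-2)\leq p<\infty$ and
\[
\alpha>\alpha_p:=(d-1)\Bigl(\frac12-\frac1p\Bigr)-\frac1p .
\]
For every $T>0$ there is a constant $C$ such that, for $0<t\leq T$,
\[
\frac1t\int_t^{2t}\bigl\|(1+t^2L)^{-\alpha/2}e^{it'\sqrt L}f\bigr\|_p^p\di t'\leq C\,\|f\|_p^p .
\]
\end{thm}

Finally, let $N$ be a M\'etivier group of dimension $d$ with sub-Laplacian $L$, and let $G=N\rtimes\RR$ be its extension by the automorphic dilations. This group has exponential volume growth. In the coordinates $(z,u)\in N\times\RR$ its right Haar measure is $\ndi z\di u$, and
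\[
\Delta=-\partial_u^2+e^{2u}L
\]
is the left-invariant sub-Laplacian whose Riesz transforms were studied by Martini and Vallarino \cite{MV}. The horizontal distribution of $G$ is not fat, but Theorem \ref{thm:main} can be lifted to $G$.

\begin{thm}\label{thm:solvable}
If $1<p<\infty$, $\alpha\geq(\dim G-1)|1/p-1/2|$ and $T>0$, then the operators $(1+t^2\Delta)^{-\alpha/2}e^{it\sqrt\Delta}$ with $|t|\leq T$ are uniformly bounded on $L^p(G)$.
\end{thm}

The thresholds for $\alpha$ in these theorems cannot be lowered. Indeed Martini, M\"uller and Nicolussi Golo \cite{MMN} proved that, for any sub-Laplacian on a $d$-dimensional manifold, uniform $L^p$-boundedness of $(1+t^2L)^{-\alpha/2}\cos(t\sqrt L)$ for small $t$ forces $\alpha\geq(d-1)|1/p-1/2|$. This also applies to Theorem \ref{thm:smoothing}, because by Sobolev embedding in time the estimate there implies a fixed-time estimate with any exponent larger than $\alpha+1/p$.

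For the Euclidean Laplacian the analogue of Theorem \ref{thm:main} is due to Miyachi \cite{Mi} and Peral \cite{Pe}, and for elliptic operators on compact manifolds to Seeger, Sogge and Stein \cite{SSS}. The elliptic theory rests on the fact that the propagator is a Fourier integral operator. For a sub-Laplacian this fails near the characteristic variety \cite{Mel}, and the sharp results in the fat case have relied on a group structure. M\"uller and Stein \cite{MSt} treated the Heisenberg groups, with strict inequality for $\alpha$. M\"uller and Seeger \cite{MSe} reached the endpoint on groups of Heisenberg type. Martini and M\"uller \cite{MM} treated all M\'etivier groups, again with strict inequality. Theorem \ref{thm:main} adds the endpoint on M\'etivier groups, but its main point is that it needs no symmetry at all. We know of no earlier estimate with this exponent on a general contact manifold, even for $d=3$.

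Local smoothing was discovered by Sogge \cite{So}. In the elliptic case the optimal gain was first obtained by Wolff \cite{Wo} in the plane for large $p$, then in a wider range by Bourgain and Demeter \cite{BD}, and on compact manifolds by Beltran, Hickman and Sogge \cite{BHS}. On Heisenberg groups, the related problem of $p$-sensitive bounds for Bochner--Riesz means has recently been studied by M\"uller, Niedorf, Seeger and Stovall \cite{MNSS}.

When $N$ is abelian, so that $\Delta$ is elliptic, the analogue of Theorem \ref{thm:solvable} is found in \cite{MT,WY}. The case of nonabelian $N$, and in particular of $N$ of Heisenberg type, was posed as an open problem by Martini and Plewa \cite{MP1}. Together with the boundedness of the Riesz transforms on $G$ \cite{MV,MP2}, Theorem \ref{thm:solvable} bounds all first horizontal derivatives of $\Delta^{-1/2}\sin(t\sqrt\Delta)f$ in $L^p$, with the same loss.

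Let us describe the proof of Theorem \ref{thm:main}. Consider the part of a wave where $\sqrt L$ has size $\lambda$ and the ordinary frequency has size $R=k\lambda$. The parameter $k$ ranges from $1$ to $\lambda$, and the corresponding geodesics make about $k$ turns in unit time. If $P$ is the principal symbol of $L$, then the differential of the Hamiltonian flow of $\sqrt P$ is unbounded as $k\to\infty$. The key observation is that the flow of $P$ itself has bounded differential over the corresponding long time interval. Consequently ordinary coherent states remain coherent under the Schr\"odinger group of $L$.

We return to the wave equation by subordination, giving each coherent state a Schr\"odinger time inversely proportional to its frequency. All phases are then linear in the frequency, so the states along a ray add up to a thin plate. Subordination costs a factor $k^{1/2}$, while the relevant rays fill a solid angle $k^{-q}$. The result is an $L^1$ bound
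\[
k^{1/2}\,k^{-q}\,R^{(d-1)/2}=\lambda^{(d-1)/2}\,k^{d/2-q},
\]
which can be summed over dyadic $k$, because fatness implies $d<2q$.

Several ingredients are borrowed. Subordination to the Schr\"odinger group is used on groups in \cite{MSe}, where that group has an explicit kernel, and the inequality $d<2q$ also enters in \cite{MM}. The expansion of a propagated coherent state goes back to Hagedorn and to Combescure and Robert \cite{Ha,CR}. The corrected coordinates of Section \ref{ss:flow} are the classical guiding centre coordinates of a particle in a magnetic field; compare \cite{CHT}. Plates and exceptional sets come from \cite{SSS}, and the iteration of decoupling in Section \ref{s:smoothing} follows \cite{PS,BHS}. For Theorem \ref{thm:solvable} we express the propagator on $G$ through functions of $L$, as is done for the heat kernel in \cite{MV}.

We do not claim that the range of $p$ in Theorem \ref{thm:smoothing} is optimal, and we do not track the growth of the constants in $T$.

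\bigskip

Section \ref{s:prelim} contains standard facts, a reduction to unit time, and the bound for the geodesic flow. Section \ref{s:packets} deals with the propagation of wave packets. Theorems \ref{thm:main} and \ref{thm:solvable} are proved in Section \ref{s:fixed}, and Theorem \ref{thm:smoothing} in Section \ref{s:smoothing}.

\bigskip

As for notation, $A\lesssim B$ stands for $A\leq CB$, and $A\sim B$ for a two-sided bound. We put $D=-i\partial$ and $\langle\theta\rangle=(1+\theta^2)^{1/2}$. The class $S^{-\alpha}$ consists of the smooth functions $b$ on $\RR$ with $|b^{(j)}(\lambda)|\lesssim_j\langle\lambda\rangle^{-\alpha-j}$ for all $j$. Lengths $|\cdot|$ are Euclidean lengths in coordinates.

\section{Preliminaries}\label{s:prelim}

\subsection{Fat distributions and their sub-Laplacians}\label{ss:facts}

By fatness, for every nonzero $v\in H_xM$ the bracket with $v$ maps $H_xM$ onto $T_xM/H_xM$. This map vanishes at $v$. Hence the structure has step $2$ and
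\begin{equation}\label{eq:dims}
q\geq2,\qquad 3\leq d\leq2q-1 .
\end{equation}
Balls of radius $r\leq\operatorname{diam}M$ have measure comparable to $r^Q$, where $Q=2d-q$ \cite{NSW}. An atom is a function $a$ supported in a ball $B$, with $|a|\leq\mu(B)^{-1}$ and $\int a\di\mu=0$; if $M$ is compact, the constant $\mu(M)^{-1}$ is an atom too. We refer to \cite{CW} for the space $H^1(M)$ and for interpolation between $H^1(M)$ and $L^2(M)$.

We use three standard properties of $L$.
\begin{enumerate}[label=(\alph*)]
\item\label{en:fps} The kernel of $\cos(t\sqrt L)$ is supported where $\dist(x,y)\leq|t|$ \cite{Mel}.
\item\label{en:schwartz} If $F\in\Sz(\RR)$, then the operators $F(t\sqrt L)$, $t>0$, are bounded on $L^p(M)$ for $1\leq p\leq\infty$, with norm at most a Schwartz seminorm of $F$. For even $F$ this follows from Gaussian heat kernel bounds \cite{JS,DOS}. In general one subtracts $F(0)e^{-\lambda^2}$ and decomposes dyadically at the origin.
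\item\label{en:subell} If $\vartheta\in C_c^\infty(M)$ and $m\in\NN$, then $\|\vartheta f\|_{W^{m,2}}\lesssim\|(1+L)^mf\|_2$, where $W^{m,2}$ is the ordinary Sobolev space \cite{RS}. In step $2$ this follows from elementary commutator estimates, whose constants depend only on the local data listed below.
\end{enumerate}

If $b\in S^0$ and $1\leq t'\leq2$, then we can write
\begin{equation}\label{eq:split}
e^{-it'\lambda}b(\lambda)=m_0(\lambda)+m_1(\lambda)\qquad(\lambda\geq0),
\end{equation}
where $m_0$ is bounded and even, $\supp\widehat m_0\subseteq[-3,3]$, and $m_1\in\Sz(\RR)$. Indeed we may assume that $b$ vanishes on $(-\infty,0]$. The Fourier transform of the even extension of the left-hand side is then a Schwartz function away from $\pm t'$, and we cut it off.

\subsection{Rescaling and the local setting}\label{ss:local}

We only use charts that carry an orthonormal frame and in which $\mu$ is Lebesgue measure. In such a chart
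\[
L=\sum_{j,l=1}^dD_j\,a_{jl}(x)\,D_l,\qquad P(x,\xi):=\sum_{j,l}a_{jl}(x)\xi_j\xi_l=\sum_{j=1}^qh_j(x,\xi)^2 ,
\]
where $h_j(x,\xi)=\langle\xi,X_j(x)\rangle$.

Most of the paper takes place in the following \emph{local setting}. We fix a chart $U$, a closed coordinate ball $K\subset U$, and the concentric ball $K_0$ of half the radius. We let $K'$ and $K^*$ be the closed $\dist$-neighbourhoods of $K$ of radii $3$ and $200$, and fix a finite atlas of a neighbourhood of $K^*$. The constants in our local estimates depend on $M$ and $L$ only through the \emph{local data}. These are the number and size of the charts and of $K$, bounds for finitely many derivatives of the frames and transition maps, and lower bounds for the Gram determinant of the frames and for the determinant in the fatness condition. About the rest of $M$ we use only that $L$ is self-adjoint and nonnegative.

To make small times uniform we rescale. Given a point $y$ in a chart, apply a rigid motion so that $y=0$ and $H_yM=\RR^q\times\{0\}$. Write $x=(x',x'')$ accordingly and put $\delta_tx=(tx',t^2x'')$. For small $r$ the ball $B(y,r)$ is comparable to the box $\{|x'|\leq r,\ |x''|\leq r^2\}$ \cite{NSW}. After the substitution $x\mapsto\delta_tx$, the measure $t^{-Q}\mu$ is Lebesgue measure and $t^2L$ is the sub-Laplacian of the frame
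\begin{equation}\label{eq:rescaled}
X_j^t(x)=\bigl(X_j'(\delta_tx),\ t^{-1}X_j''(\delta_tx)\bigr).
\end{equation}
Since $X_j''(0)=0$, this frame is smooth in $(t,x)$ up to $t=0$. Moreover $[X_j^0,X_l^0]=(0,[X_j,X_l]''(0))$, so the limit frame is fat on all of $\RR^d$.

By compactness we obtain the following statement, in which we use the rescaled chart for small $t$ and the original atlas otherwise. \emph{There is $r_0\in(0,1)$ such that, for all $y\in M$ and $0<t\leq T$, the operator $t^2L$ with the distance $\dist/t$ fits the local setting with uniform local data and $B(y,r_0t)\subseteq K_0$.} On a M\'etivier group this is immediate by translation and dilation.

\subsection{The geodesic flow}\label{ss:flow}

Let $V=\{P,\cdot\}$ be the Hamiltonian vector field of $P$ and let $\Phi_s$ be its flow. Thus $\dot x=\partial_\xi P$ and $\dot\xi=-\partial_xP$.

Work in a chart, in a region where $|\xi|\sim1$ and $P$ is small. There the matrix $(\{h_j,h_l\})$ has a bounded inverse, by fatness. For each coordinate $z_i$ of $z=(x,\xi)$, let the functions $c_{il}$ solve $\sum_l\{h_j,h_l\}c_{il}=\{h_j,z_i\}$, and put $\tilde z_i=z_i-\sum_lc_{il}h_l$. Then
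\begin{equation}\label{eq:guiding}
|\tilde z-z|\lesssim P^{1/2},\qquad V\tilde z_i=-2\sum_{j,l}\{h_j,c_{il}\}\,h_jh_l .
\end{equation}
So these corrected coordinates move with speed $O(P)$ rather than $O(P^{1/2})$.

\begin{lem}\label{lem:flow}
Let $y\in K$, $1/2\leq|\omega|\leq2$, $\kappa=P(y,\omega)^{1/2}$ and $(x_s,\xi_s)=\Phi_s(y,\omega)$. If $0\leq s'\leq s$ and $s\kappa\leq65$, then $x_s\in K^*$, $|\xi_s|\sim1$, and the differential of $\Phi_{s-s'}$ at $(x_{s'},\xi_{s'})$ has norm $\lesssim1$.
\end{lem}

\begin{proof}
The function $P$ is conserved, and the base curve is horizontal with speed $2\kappa$. So this curve has length at most $130$. It can be divided into boundedly many arcs, each lying well inside one chart, and it is enough to consider one arc. Since $|\dot\xi|\lesssim\kappa|\xi|$, we have $|\xi_s|\sim1$. If $\kappa$ is bounded below, then $s$ is bounded and the last claim is clear.

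For small $\kappa$, the quadratic form
\[
\mathbf g=\sum_i(\ndi\tilde z_i)^2+\sum_j(\ndi h_j)^2
\]
is comparable to the Euclidean metric along the trajectory. There $\ndi(V\tilde z_i)=O(\kappa)$ by \eqref{eq:guiding}, and
\[
\ndi(Vh_j)=2\sum_l\{h_l,h_j\}\di h_l+O(\kappa).
\]
As $(\{h_l,h_j\})$ is skew-symmetric, the Lie derivative of $\mathbf g$ along $V$ is $O(\kappa)$. Gronwall's inequality now bounds the differential by $Ce^{Cs\kappa}$.
\end{proof}

We also recall the Poincar\'e--Cartan identity. The action of the trajectory is $\int_0^s(\xi\cdot\dot x-P)=s\kappa^2$, and therefore, as forms in the variables $(y,\omega,s)$,
\begin{equation}\label{eq:action}
\ndi(s\kappa^2)=\xi_s\cdot\ndi x_s-\omega\cdot\ndi y-\kappa^2\di s .
\end{equation}

\section{Wave packet estimates for the sub-Laplacian}\label{s:packets}

We work in the local setting. For $\lambda\geq1$ and $t\in[1,2]$ let
\[
T_\lambda=e^{-it\sqrt L}\,\chi(\sqrt L/\lambda),
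\]
where $\chi$ ranges in a bounded set of smooth functions supported in $[1/2,2]$. Given a frequency $R\geq1$, we put
\[
k=R/\lambda,\qquad\Lambda=\lambda/k=R/k^2,\qquad\delta=\frac1{40d}.
\]
An error term is called \emph{negligible} if its $L^2$-norm is $O((\lambda+R)^{-n})$, where $n$ can be prescribed at will; the other constants may depend on $n$. In this section $R$ is large.

\subsection{Packets and the Schr\"odinger group}

Let $x_0\in K^*$ and $|\xi_0|\sim1$. A \emph{packet at $(x_0,\xi_0)$} is a family $u=(u_\rho)_{\rho>0}$ of functions on $M$ which, in a chart containing $x_0$ well inside, has the form
\[
u_\rho(x)=e^{i\rho\,\xi_0\cdot(x-x_0)}\,w\bigl(\rho/R,\ \rho^{1/2}(x-x_0)\bigr).
\]
Here the profile $w(\tau,Y)$ lies in a bounded subset of $\Sz(\RR\times\RR^d)$, independent of all parameters, and is supported where $1/2\leq\tau\leq2$ and $|Y|\lesssim R^{1/4}$. We always write $\tau=\rho/R$.

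This notion does not depend on the chart. Indeed a change of chart produces a bi-Lipschitz substitution in $Y$ and a factor $e^{i\gamma(\tau,Y)}$, where the real function $\gamma$ is $\rho$ times a second-order Taylor remainder. Both have uniformly polynomially bounded derivatives in $(\tau,Y)$.

Let $\varepsilon=\rho^{-1/2}$ and $\kappa=P(x_0,\xi_0)^{1/2}$. The operator $L/\rho$ acts on the profile as
\begin{equation}\label{eq:conj}
\begin{split}
&\varepsilon^{-2}\sum_{j,l}(\xi_{0,j}+\varepsilon D_j)\,a_{jl}(x_0+\varepsilon Y)\,(\xi_{0,l}+\varepsilon D_l)\\
&\qquad=\rho\kappa^2+\varepsilon^{-1}(\partial_xP\cdot Y+\partial_\xi P\cdot D)+\mathcal P ,
\end{split}
\end{equation}
where the derivatives of $P$ are taken at $(x_0,\xi_0)$, and the $a_{jl}$ are extended to $\RR^d$ with bounded derivatives. By Taylor's formula,
\[
\mathcal P=\sum_{0\leq j<J}\varepsilon^j\mathcal P_j+O(\varepsilon^J)
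\]
as operators on $\Sz$, for each $J$. The $\mathcal P_j$ are differential operators with polynomial coefficients, independent of $\rho$ and uniformly bounded on $\Sz$. The operator $\mathcal P_0$ is the Weyl quantisation of the quadratic term in the Taylor expansion of $P$.

\begin{lem}\label{lem:energy}
Let $u$ be a packet at $(x_0,\xi_0)$. Then $(1+R^{1/2}\kappa)^{-1}(L/\rho-\rho\kappa^2)u_\rho$ is a packet at the same point. If $\rho\kappa\notin[\lambda/4,4\lambda]$, then for every $m\in\NN$
\[
\|T_\lambda u_\rho\|_2\lesssim_m\Bigl(\frac{R^{1/2}}{\lambda+R\kappa}\Bigr)^m .
\]
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:conj}, since $|\ndi P|\lesssim\kappa$. By iteration,
\[
\|(L-\rho^2\kappa^2)^mu_\rho\|_2\lesssim(R+R^{3/2}\kappa)^m .
\]
If $\rho\kappa\notin[\lambda/4,4\lambda]$ and $\rho\sim R$, then $|E-\rho^2\kappa^2|\gtrsim(\lambda+R\kappa)^2$ whenever $\chi(\sqrt E/\lambda)\neq0$. The spectral theorem gives the second claim when $R^{1/2}\leq\lambda+R\kappa$, and otherwise it is trivial.
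\end{proof}

In the rest of this section $u$ is a packet at $(y,\omega)$, where $y\in K$ and $|\omega|=1$. We use the notation $\kappa$, $x_s$, $\xi_s$ of Lemma \ref{lem:flow}.

\begin{prp}\label{prp:coherent}
Let $0\leq s\leq8R^{1/2-\delta}$, $s\kappa\leq64$ and $n\in\NN$. There is a packet $v$ at $(x_s,\xi_s)$ such that, for all $\rho$,
\[
\bigl\|e^{-isL/\rho}u_\rho-e^{i\rho s\kappa^2}v_\rho\bigr\|_2\lesssim R^{-n}.
\]
\end{prp}

\begin{proof}
As in Lemma \ref{lem:flow}, we may assume that the trajectory stays well inside one chart. We look for an approximate solution of $(i\partial_\sigma-L/\rho)f=0$, for $0\leq\sigma\leq s$, of the form
\[
e^{i\rho[\sigma\kappa^2+\xi_\sigma\cdot(x-x_\sigma)]}\,W\bigl(\sigma,\tau,\rho^{1/2}(x-x_\sigma)\bigr).
\]
By Hamilton's equations and $\xi_\sigma\cdot\dot x_\sigma=2\kappa^2$, the operator $i\partial_\sigma$ acts on $W$ as
\[
\rho\kappa^2+\varepsilon^{-1}(\partial_xP\cdot Y+\partial_\xi P\cdot D)+i\partial_\sigma .
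\]
In view of \eqref{eq:conj}, the equation becomes $i\partial_\sigma W=\mathcal P(\sigma)W$, where $\mathcal P(\sigma)$ is formed at $(x_\sigma,\xi_\sigma)$.

The propagator $\mathcal U(\sigma,\sigma')$ of the quadratic Hamiltonian $\mathcal P_0(\sigma)$ is metaplectic. It is unitary on $L^2(\RR^d)$, and conjugation by it transforms the operators $(Y,D)$ by the differential of $\Phi_{\sigma-\sigma'}$; see \cite{CR} or \cite[Chapter 11]{Z}. Using the seminorms $\|Y^\beta D^\gamma w\|_2$, we deduce from Lemma \ref{lem:flow} that the $\mathcal U(\sigma,\sigma')$ are uniformly bounded on $\Sz(\RR^d)$ for $0\leq\sigma'\leq\sigma\leq s$.

Let $w$ be the profile of $u$, and define
\[
W_0(\sigma)=\mathcal U(\sigma,0)w,\qquad W_j(\sigma)=-i\int_0^\sigma\mathcal U(\sigma,\sigma')\sum_{l=1}^j\mathcal P_l(\sigma')W_{j-l}(\sigma')\di\sigma'.
\]
The operators here do not depend on $\tau$. So, by induction, each Schwartz seminorm of $W_j$ in $(\tau,Y)$ is $O((1+s)^j)$. Since $\varepsilon=(\tau R)^{-1/2}$ and $\varepsilon(1+s)\lesssim R^{-\delta}$, the function $W=\sum_{j<J}\varepsilon^jW_j$ is bounded in $\Sz$, and
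\[
(i\partial_\sigma-\mathcal P)W=O\bigl(\varepsilon^J(1+s)^{J-1}\bigr)\quad\text{in }\Sz .
\]
Cutting $W$ off to $|Y|\lesssim R^{1/4}$ adds errors smaller than any power of $1/R$. By Duhamel's formula, the approximate solution differs from the true one by $O(R^{-\delta J})$ in $L^2(M)$. It remains to take $J\geq n/\delta$.
\end{proof}

\subsection{Packets and the wave group}

The next formula is of the type used in \cite{MSe}.

\begin{lem}\label{lem:subord}
There is a function $c$, supported in $[1/8,4]$ and with uniformly bounded derivatives of all orders, such that for all $\rho>0$ and $n\in\NN$
\[
T_\lambda=\frac{\lambda^{3/2}}\rho\int e^{-i\rho t^2/(4s)}\,c(\lambda s/\rho)\,e^{-isL/\rho}\di s+O_{L^2\to L^2}(\lambda^{-n}).
\]
\end{lem}

\begin{proof}
By Fourier inversion, $T_\lambda=\int I(\lambda\sigma)e^{-i\sigma L}\di\sigma$, where
\[
I(v)=\frac{\lambda^2}\pi\int e^{i\lambda(vr^2-tr)}\chi(r)\,r\di r .
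\]
If $v\notin[1/6,3]$, then $|2vr-t|\gtrsim\langle v\rangle$ on $\supp\chi$, so $I(v)$ decays faster than any power of $\lambda\langle v\rangle$. For $v\in[1/8,4]$ write $vr^2-tr=v(r-t/2v)^2-t^2/4v$. Stationary phase shows that $\lambda^{-3/2}e^{i\lambda t^2/(4v)}I(v)$ is bounded there with all its derivatives. Insert a cutoff in $v$ and substitute $\sigma=s/\rho$.
\end{proof}

For $\rho\in[R/2,2R]$, only times $s\in[k/16,8k]$ occur in this formula. We now add up the members of a packet. Put
\[
\bar u=\int u_{\tau R}\di\tau
\]
and
\[
\theta(s)=kR^{1/2}\Bigl(\kappa^2-\frac{t^2}{4s^2}\Bigr),\qquad\phi_s(x)=s\kappa^2-\frac{t^2}{4s}+\xi_s\cdot(x-x_s).
\]
Expressions involving $x-x_s$ refer to a chart containing $x_s$ well inside, and are used only for $x$ near $x_s$.

\begin{prp}\label{prp:plate}
Assume that $\lambda>R^{1/2+\delta}$. If $k\kappa\notin[1/8,8]$, then $T_\lambda\bar u$ is negligible. Otherwise, up to a negligible error,
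\begin{equation}\label{eq:plate}
|T_\lambda\bar u(x)|\lesssim k^{1/2}\int_{k/16}^{8k}\bigl(1+R|\phi_s(x)|+R^{1/2}|x-x_s|\bigr)^{-d-2}\,\frac{\theta'(s)\di s}{\langle\theta(s)\rangle^2}.
\end{equation}
In either case
\begin{equation}\label{eq:plateL1}
\|T_\lambda\bar u\|_{L^1(K')}\lesssim k^{1/2}R^{-(d+1)/2}.
\end{equation}
\end{prp}

\begin{proof}
The first claim follows from Lemma \ref{lem:energy}. So let $k\kappa\in[1/8,8]$. Then $1\lesssim k\leq R^{1/2-\delta}$ and $R^{1/2}\kappa\sim\Lambda^{1/2}\geq1$. In Lemma \ref{lem:subord} write
\[
e^{-i\rho t^2/(4s)}e^{-isL/\rho}u_\rho=e^{-i\Psi(s)}\,e^{-is(L/\rho-\rho\kappa^2)}u_\rho,\qquad\Psi(s)=\rho\Bigl(\frac{t^2}{4s}+s\kappa^2\Bigr).
\]
Let $\partial=\Lambda^{-1/2}\partial_s$. Then $\partial\Psi=\tau\theta$, and so
\[
e^{-i\Psi}=(1-i\tau\theta)^{-1}(1+\partial)e^{-i\Psi}.
\]
We integrate by parts twice by means of this identity. For $j\geq1$ we have $\partial^j\theta=O(\Lambda^{(1-j)/2}k^{-j})=O(1)$, and the derivatives of $c(s/k\tau)$ with respect to $\partial$ and $\partial_\tau$ are bounded too. When $\partial$ falls on $e^{-is(L/\rho-\rho\kappa^2)}u_\rho$, it replaces $u$ by another packet, by Lemma \ref{lem:energy}. Finally $\theta'\sim\Lambda^{1/2}/k$, so that $\lambda^{3/2}/R\sim k^{1/2}\theta'$. Hence, up to a negligible error,
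\[
T_\lambda u_\rho=k^{1/2}\int_{k/16}^{8k}e^{-i\rho t^2/(4s)}\,e^{-isL/\rho}u^s_\rho\ \frac{\theta'(s)\di s}{\langle\theta(s)\rangle^2},
\]
where the $u^s$ are packets at $(y,\omega)$, uniformly in $s$.

By Proposition \ref{prp:coherent}, up to a negligible error,
\[
e^{-i\rho t^2/(4s)}\,e^{-isL/\rho}u^s_\rho(x)=e^{i\tau R\phi_s(x)}\,w^s\bigl(\tau,(\tau R)^{1/2}(x-x_s)\bigr)
\]
for some profiles $w^s$. The function $\phi_s$ does not depend on $\tau$, so integration by parts in $\tau$ gives \eqref{eq:plate}. As $\phi_s$ is affine with gradient $|\xi_s|\sim1$,
\begin{equation}\label{eq:volume}
\int\bigl(1+R|\phi_s(x)|+R^{1/2}|x-x_s|\bigr)^{-d-1}\di x\lesssim R^{-(d+1)/2},
\end{equation}
and \eqref{eq:plateL1} follows.
\end{proof}

When $\lambda$ is close to $R^{1/2}$, the expansion in Proposition \ref{prp:coherent} is no longer available. In that range it suffices to know that packets hardly move. Put
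\[
\kappa_0=R^{-1/2+2\delta},\qquad\ell_0=R^{-1/2+6\delta}.
\]

\begin{prp}\label{prp:tube}
Assume that $R^{1/2-\delta}\leq\lambda\leq R^{1/2+\delta}$. If $\kappa>\kappa_0$, then $T_\lambda u_\rho$ is negligible. If $\kappa\leq\kappa_0$, then $T_\lambda u_\rho$ is negligible outside a set of the form $\{|x-y|\leq C\ell_0\}$.
\end{prp}

\begin{proof}
The first claim follows from Lemma \ref{lem:energy}. By Lemma \ref{lem:subord}, it is enough to prove the second one for $f(s)=e^{-is\hbar L}u_\rho$, where $\hbar=1/\rho$ and $0\leq s\leq8R^{1/2+\delta}$.

For $j\geq0$ take a smooth function $\eta_j$, equal to $1$ on $[0,j+2]$ and to $0$ on $[j+5/2,\infty)$. In a small fixed neighbourhood of $(y,\omega)$ set
\[
a_j=\eta_j\bigl(\ell_0^{-2}|\tilde z-(y,\omega)|^2+\kappa_0^{-2}P\bigr).
\]
By \eqref{eq:guiding}, $a_j$ is supported within distance $O(\ell_0)$ of $(y,\omega)$, and we extend it by zero. It belongs to the class $\mathcal A$ of the symbols whose derivatives of order $m$ are $O(\kappa_0^{-m})$. Since $\kappa_0\sim\hbar^{1/2-2\delta}$, the semiclassical Weyl calculus applies to this class \cite[Chapter 4]{Z}. Let $A_j=\vartheta\,a_j^w(x,\hbar D)\,\vartheta$, where $\vartheta\in C_c^\infty(U)$ equals $1$ near $K$.

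By \eqref{eq:guiding} and $VP=0$, we have $Va_j\in\kappa_0^2\ell_0^{-1}\mathcal A$. The Weyl symbol of $\hbar^2L$ is $P$ plus $\hbar^2$ times a smooth function of $x$, and the expansion of a commutator has no terms of even order. Therefore
\[
\|[\hbar L,A_j]\|_{2\to2}\lesssim\kappa_0^2\ell_0^{-1}+\hbar^2\kappa_0^{-3}\lesssim R^{-1/2-2\delta}.
\]
Since $a_{j+1}=1$ near $\supp a_j$, the operator $[\hbar L,A_{j+1}]A_j$ is $O(\hbar^\infty)$. Since $a_j=1$ on a ball of radius comparable to $\kappa_0$ around $(y,\omega)$, also $(1-A_j)u_\rho=O(\hbar^\infty)$. Duhamel's formula for $(1-A_{j+1})f$ now gives
\[
\sup_s\|(1-A_{j+1})f(s)\|_2\lesssim R^{-\delta}\sup_s\|(1-A_j)f(s)\|_2+O(\hbar^\infty).
\]
Thus $f(s)=A_jf(s)+O(R^{-j\delta})$ in $L^2$. The function $A_jf(s)$ is negligible where $|x-y|\geq C_j\ell_0$, and $j$ is arbitrary.
\end{proof}

\section{Fixed-time estimates}\label{s:fixed}

\subsection{Dyadic pieces}

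We remain in the local setting, and from now on $\lambda$ and $R$ range over $\{1,2,4,\dots\}$. Choose $\psi\in C_c^\infty((1/2,2))$ with $\sum_{j\in\ZZ}\psi(2^{-j}\cdot)=1$ on $(0,\infty)$. Choose an even $g\in C_c^\infty(\RR^d)$ with small support and equal to $1$ near $0$. Define
\[
\pi_R(x)=g(R^{1/2}x)\,(2\pi)^{-d}\int e^{i\xi\cdot x}\psi(|\xi|/R)\di\xi .
\]
Omitting the factor $g$ changes $\pi_R$ by $O(R^{-\infty})$ in $\Sz$. Hence there is $\pi_0\in C_c^\infty(\RR^d)$ with small support such that
\begin{equation}\label{eq:LP}
f=\pi_0*f+\sum_R\pi_R*f,
\end{equation}
where $*$ is Euclidean convolution in the chart $U$. In polar coordinates,
\begin{equation}\label{eq:polar}
\pi_R(\cdot-y)=R^d\int_{|\omega|=1}\bar u^{y,\omega}\di\omega,
\end{equation}
where $u^{y,\omega}_\rho(x)=(2\pi)^{-d}\psi(\tau)\tau^{d-1}e^{i\rho\omega\cdot(x-y)}g(R^{1/2}(x-y))$ is a packet at $(y,\omega)$. The functions $R^{-1}\partial_j\pi_R(\cdot-y)$ have a representation of the same kind. Fix $c_0\in(0,1)$ such that $c_0P(y,\omega)^{1/2}<1/8$ for all $y\in K$ and $|\omega|=1$.

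\begin{prp}\label{prp:dyadic}
For $y\in K$ and $|\gamma|\leq1$, let $W=R^{-|\gamma|}T_\lambda[\partial^\gamma\pi_R(\cdot-y)]$.
\begin{enumerate}[label=(\roman*)]
\item\label{en:neg} If $\lambda<R^{1/2-\delta}$ or $k\leq c_0$, then $W$ is negligible.
\item\label{en:tube} If $R^{1/2-\delta}\leq\lambda\leq R^{1/2+\delta}$, then $\|W\|_{L^1(K')}\lesssim\lambda^{(d-q)/2+1/4}$.
\item\label{en:bulk} If $\lambda>R^{1/2+\delta}$ and $k>c_0$, then $\|W\|_{L^1(K')}\lesssim\lambda^{(d-1)/2}k^{d/2-q}$.
\end{enumerate}
In all cases
\begin{equation}\label{eq:dyadic}
\|W\|_{L^1(K')}\lesssim\lambda^{(d-1)/2}\min\{k,k^{-1}\}^{1/8}.
\end{equation}
\end{prp}

\begin{proof}
For bounded $R$ the function $W$ is negligible, because $\pi_R\in C_c^\infty$. So let $R$ be large.

\ref{en:neg} The $W^{-m,2}$-norm of $R^{-|\gamma|}\partial^\gamma\pi_R$ is $O(R^{d/2-m})$. By property \ref{en:subell} and duality, $\|W\|_2\lesssim R^{d/2-m}\lambda^{2m}$ for all $m$, which settles the case $\lambda<R^{1/2-\delta}$. If $k\leq c_0$, then $k\kappa<1/8$ for all $\omega$, and Proposition \ref{prp:plate} applies.

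\ref{en:tube} By Proposition \ref{prp:tube} we may restrict \eqref{eq:polar} to the directions with $\kappa\leq\kappa_0$, which have measure $O(\kappa_0^q)$. By Plancherel's theorem the remaining function has $L^2$-norm $O((R^d\kappa_0^q)^{1/2})$. Its image under $T_\lambda$ is negligible outside a set of measure $O(\ell_0^d)$. Hence
\[
\|W\|_{L^1(K')}\lesssim(\ell_0^dR^d\kappa_0^q)^{1/2}\leq R^{(d-q)/4+1/10}\leq\lambda^{(d-q)/2+1/4},
\]
where we used $R\leq\lambda^{2+6\delta}$ and the value of $\delta$.

\ref{en:bulk} The directions with $k\kappa\leq8$ have measure $O(k^{-q})$. So \eqref{eq:polar} and Proposition \ref{prp:plate} give the bound
\[
R^d\,k^{-q}\,k^{1/2}R^{-(d+1)/2}=\lambda^{(d-1)/2}k^{d/2-q}.
\]

Finally \eqref{eq:dyadic} follows from \eqref{eq:dims}, since $1\leq k\leq\lambda^2$ in case \ref{en:tube}.
\end{proof}

For the endpoint we need a gain when the datum has small support. Here a polynomial loss in $k$ is acceptable.

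\begin{prp}\label{prp:exceptional}
Assume that $\lambda>R^{1/2+\delta}$ and $k>c_0$. Let $f$ be supported in a Euclidean ball $B\subseteq K$ of radius $r\gtrsim1/R$. Then, for $1\leq A\leq\lambda$,
\[
\|T_\l(\pi_R*f)\|_{L^1(K')}\lesssim(Ak^3)^{(d+1)/2}\,r^{1/2}\|\pi_R*f\|_2+A^{-1}\lambda^{(d-1)/2}\|f\|_1 .
\]
\end{prp}

\begin{proof}
Let $\ell=Ak^3r^{1/2}$. If $\ell$ is bounded below, the claim follows from the $L^2$-boundedness of $T_\lambda$. So assume that $\ell$ is small.

Call $(y,\omega,s)$ admissible if $y\in B$, $|\omega|=1$, $k\kappa\in[1/8,8]$, $s\in[k/16,8k]$ and $|\theta(s)|\leq A$. Let $E$ be the union, over all admissible triples, of the plates
\[
\{x:R|\phi_s(x)|+R^{1/2}|x-x_s|\leq A\}.
\]
By \eqref{eq:plate}, \eqref{eq:volume} and $\int_{|\theta|>A}\langle\theta\rangle^{-2}\di\theta\lesssim A^{-1}$, the bound in Proposition \ref{prp:dyadic}\ref{en:bulk} improves by a factor $A^{-1}$ off $E$, for all $y\in B$. This accounts for the second term. The first term will follow from the Cauchy--Schwarz inequality, once we show that $E$ lies in a set of measure $O((Ak^3)^{d+1}r)$.

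Cover the unit sphere by $O(r^{-(d-1)/2})$ caps of diameter $r^{1/2}$, and consider two admissible triples with directions in the same cap. Both satisfy
\[
|\kappa^2-t^2/4s^2|\lesssim Ar^{1/2},
\]
and their values of $\kappa$ differ by $O(r^{1/2})$. So their values of $s$ differ by $O(\ell)$. On the segment joining the two triples we have $s\kappa\leq65$ and $|\kappa^2-t^2/4s^2|\lesssim\ell$. By Lemma \ref{lem:flow}, the point $(x_s,\xi_s)$ moves by $O(\ell)$ along this segment.

Fix $x$ in one of the two plates, so that $|x-x_s|\lesssim\ell$ along the segment. We may compute $\phi_s(x)$ in a single chart, as a change of chart alters it by $O(\ell^2)$. By \eqref{eq:action}, its differential with respect to $(y,\omega,s)$ is
\[
-\omega\cdot\ndi y+\Bigl(\frac{t^2}{4s^2}-\kappa^2\Bigr)\ndi s+(x-x_s)\cdot\ndi\xi_s .
\]
Hence $\phi_s(x)$ changes by $O(r+\ell^2)=O(\ell^2)$ along the segment.

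It follows that all the plates belonging to one cap lie in a box with one side $O(\ell^2)$ and $d-1$ sides $O(\ell)$. The total measure of these boxes is $O(r^{-(d-1)/2}\ell^{d+1})$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We prove a slightly more general statement, which is also needed on $G$.

\begin{prp}\label{prp:symbols}
Let $b\in S^{-\alpha}$ and $T>0$. The operators $e^{\pm it\sqrt L}\,b(t\sqrt L)$ with $0<t\leq T$ map $H^1(M)$ to $L^1(M)$ if $\alpha\geq(d-1)/2$, and $L^1(M)$ to itself if $\alpha>(d-1)/2$. Their norms are at most a seminorm of $b$ that does not depend on $t$. On a M\'etivier group this holds for all $t>0$.
\end{prp}

\begin{proof}
The last claim follows from the others by dilation. By complex conjugation it suffices to consider the minus sign.

We first show that the images of atoms are uniformly bounded in $L^1(M)$. This is enough for the $H^1$ bound, as the operator is continuous from $L^1(M)$ to distributions. Use the splitting \eqref{eq:split}. The term $m_1$ is bounded on $L^1(M)$ by property \ref{en:schwartz}. The term $m_0$ is bounded on $L^2(M)$ and enlarges supports by at most $3t$, by property \ref{en:fps}. So atoms of radius $\gtrsim t$, and the constant atom, are dealt with by the Cauchy--Schwarz inequality and doubling.

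For the other atoms we rescale around the centre, as in Section \ref{ss:local}. We are then in the local setting, and $a$ is supported in a box $\{|x'|\leq r,\ |x''|\leq r^2\}\subseteq K_0$ with $r$ small. Moreover $|a|\lesssim r^{-Q}$ and $\int a=0$. By \eqref{eq:split} again, we only need to bound $e^{-i\sqrt L}b(\sqrt L)a$ in $L^1(K')$.

Decompose $b$ dyadically. The compactly supported part is covered by property \ref{en:schwartz}, and the rest gives $\sum_\lambda\lambda^{-(d-1)/2}T_\lambda a$, with $\chi$ depending on $\lambda$. The contribution of $\pi_0*a$ in \eqref{eq:LP} is bounded in $L^2$. It remains to sum the quantities
\[
I(\lambda,k)=\lambda^{-(d-1)/2}\|T_\lambda(\pi_R*a)\|_{L^1(K')}.
\]
By \eqref{eq:dyadic} and the cancellation of $a$,
\begin{equation}\label{eq:I1}
I(\lambda,k)\lesssim\min\{k,k^{-1}\}^{1/8}\min\{1,k\lambda r\}.
\end{equation}

\smallskip
\emph{I. Terms with $\lambda r\leq1$.} The last factor in \eqref{eq:I1} is at most $(k\lambda r)^{1/16}$, so these terms have a bounded sum.

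\smallskip
\emph{II. Terms with $\lambda r>1$.} Put $A=(\lambda r)^{1/(10d)}$. For fixed $\lambda$, the terms with $k>A$ add up to $O(A^{-1/8})$ by \eqref{eq:I1}. Those with $k\leq c_0$ add up to $O(\lambda^{-1})$ by Proposition \ref{prp:dyadic}\ref{en:neg}.

If $c_0<k\leq A$, then Proposition \ref{prp:exceptional} applies. Integrating the bound $|\pi_R(x)|\lesssim R^d(1+R|x'|)^{-q-1}$ over a translate of the box gives $\|\pi_R*a\|_\infty\lesssim R^{d-q}r^{-q}$. Since $\|\pi_R*a\|_1\lesssim1$, we obtain
\[
r^{1/2}\|\pi_R*a\|_2\lesssim R^{(d-1)/2}(Rr)^{-(q-1)/2}\lesssim(k\lambda)^{(d-1)/2}(\lambda r)^{-1/2}.
\]
Therefore
\[
I(\lambda,k)\lesssim A^{2(d+1)+(d-1)/2-5d}+A^{-1}\lesssim A^{-1}.
\]
There are $O(1+\log A)$ such values of $k$. Hence $\sum_kI(\lambda,k)\lesssim(\lambda r)^{-1/(80d)}$, and this can be summed over $\lambda>1/r$.

\smallskip
For the $L^1$ bound, split the datum into pieces supported in balls of radius $r_0t$, and make the same reductions. By \eqref{eq:LP} and \eqref{eq:dyadic}, $T_\lambda$ maps $L^1(K)$ to $L^1(K')$ with norm $O(\lambda^{(d-1)/2})$. This can be summed against $\lambda^{-\alpha}$.
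\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Parts (ii) and (iii) follow from Proposition \ref{prp:symbols} and duality. For (i), consider the analytic family
\[
(1+t^2L)^{-\beta(d-1)/4}e^{it\sqrt L},\qquad0\leq\Re\beta\leq1 .
\]
It is unitary on $L^2(M)$ for $\Re\beta=0$. For $\Re\beta=1$ it maps $H^1(M)$ to $L^1(M)$, with norm growing polynomially in $\Im\beta$. Complex interpolation and duality give (i) with equality for $\alpha$. Larger $\alpha$ follow because negative powers of $1+t^2L$ are contractions on $L^p(M)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:solvable}}

In this subsection $L$ is the sub-Laplacian of $N$, $d=\dim N$, and $u,v$ are real variables. We may assume that $0<t\leq T$, $1<p<2$ and $\alpha=d(1/p-1/2)$.

\smallskip
\emph{I. An explicit analytic family.} The spectral decomposition of $L$ turns $\Delta$ into a direct integral of the operators $\mathcal H=-\partial_u^2+\xi^2e^{2u}$ on $L^2(\RR)$, where $\xi\geq0$; compare \cite{MP2}. The integral kernel of $\mathcal H^{-1/2}\sin(t\sqrt{\mathcal H})$ is the classical Riemann function
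\[
\tfrac12J_0\bigl(\xi\,r_t(u,v)\bigr)\mathbf 1_{\{|u-v|<t\}},\qquad r_t(u,v)^2=2e^{u+v}(\cosh t-\cosh(u-v)).
\]
To verify this, put $A=e^{u+t}-e^v$ and $B=e^v-e^{u-t}$. Then $r_t^2=AB$ and $\partial_t^2+\mathcal H=e^{2u}(4\partial_A\partial_B+\xi^2)$. This operator annihilates $J_0(\xi\sqrt{AB})$, which equals $1$ on the two characteristics $|u-v|=t$.

For $\Re\beta>0$ define
\[
F_\beta(\lambda)=\frac1{\Gamma(\beta+1)}\int_{-1}^1\Bigl(\frac{\cosh t-\cosh t\sigma}{t^2}\Bigr)^\beta e^{i\lambda\sigma}\di\sigma,\qquad\mathcal J_\beta(\lambda)=(\lambda/2)^{-\beta}J_\beta(\lambda).
\]
Integration by parts gives
\[
F_\beta(t\lambda)=\frac{2t^{-2\beta-1}}{\Gamma(\beta)}\int_0^t(\cosh t-\cosh\sigma)^{\beta-1}\sinh\sigma\,\frac{\sin\sigma\lambda}\lambda\di\sigma .
\]
Insert the Riemann function, expand $J_0$ in its power series, and integrate term by term in the variable $\cosh\sigma-\cosh(u-v)$. Each term is a beta integral, and the result is
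\begin{equation}\label{eq:lift}
\begin{split}
&F_\beta(t\sqrt\Delta)f(\cdot,u)\\
&\quad=\frac1t\int_{|u-v|<t}\Bigl(\frac{\cosh t-\cosh(u-v)}{t^2}\Bigr)^\beta\mathcal J_\beta\bigl(r_t(u,v)\sqrt L\bigr)f(\cdot,v)\di v .
\end{split}
\end{equation}

The function $t^{-2}(\cosh t-\cosh t\sigma)/(1-\sigma^2)$ is smooth and positive for $0\leq t\leq T$ and $\sigma\in\RR$. Hence $F_\beta$ extends to an entire function of $\beta$. By the usual endpoint expansion,
\begin{equation}\label{eq:asympt}
F_\beta(\lambda)=\sum_\pm e^{\pm i\lambda}b^\pm_\beta(\lambda),\qquad b^\pm_\beta\in S^{-\Re\beta-1},
\end{equation}
where, as $\lambda\to+\infty$,
\[
b^\pm_\beta(\lambda)=\Bigl(\frac{\sinh t}t\Bigr)^\beta e^{\mp i\pi(\beta+1)/2}\lambda^{-\beta-1}\bigl(1+O(1/\lambda)\bigr).
\]
By Poisson's integral, $\mathcal J_\beta$ has a decomposition like \eqref{eq:asympt} with symbols in $S^{-\Re\beta-1/2}$. On vertical strips all these symbol bounds are uniform in $t$ and grow at most exponentially in $|\Im\beta|$.

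\smallskip
\emph{II. Interpolation.} For $\Re\beta=-1$ the operator $F_\beta(t\sqrt\Delta)$ is bounded on $L^2(G)$. For $\Re\beta=d/2-1$ the operators $\mathcal J_\beta(r\sqrt L)$, $r>0$, are uniformly bounded from $H^1(N)$ to $L^1(N)$, by Proposition \ref{prp:symbols}. So \eqref{eq:lift} shows that $F_\beta(t\sqrt\Delta)$ then maps $L^1(\RR;H^1(N))$ to $L^1(G)$, uniformly in $t$.

The complex interpolation spaces between $L^1(\RR;H^1(N))$ and $L^2(G)$ are the spaces $L^p(G)$ \cite[Theorem 5.1.2]{BL}. Hence $F_\beta(t\sqrt\Delta)$ is bounded on $L^p(G)$, uniformly in $t$, for each $\beta$ with $\Re\beta=\alpha-1$.

\smallskip
\emph{III. Separation of the two half-waves.} Take $\beta_1=\alpha-1$ and $\beta_2=\alpha-1+i$. For large $\lambda$ the matrix $(b^\pm_{\beta_j}(\lambda))$ has determinant of size $\lambda^{-2\alpha}$, because $e^{\pi/2}\neq e^{-\pi/2}$. By Cramer's rule, there are $c_1,c_2,c_3\in S^0$, bounded uniformly in $t$, such that
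\[
(1+\lambda^2)^{-\alpha/2}e^{i\lambda}=c_1(\lambda)F_{\beta_1}(\lambda)+c_2(\lambda)F_{\beta_2}(\lambda)+c_3(\lambda)\qquad(\lambda\geq0).
\]
The operators $c_j(t\sqrt\Delta)$ are uniformly bounded on $L^p(G)$ by the Mihlin--H\"ormander theorem for $\Delta$ of Martini, Ottazzi and Vallarino \cite{MOV}. This proves Theorem \ref{thm:solvable}.\qed

\section{Local smoothing}\label{s:smoothing}

In this section $q=d-1$ and $2d/(d-2)\leq p<\infty$. The condition on $p$ is equivalent to
\begin{equation}\label{eq:range}
\alpha_p\geq1/2-1/p .
\end{equation}
On balls and time intervals of size $1/k$, the part of the propagator with parameter $k$ is an ordinary Fourier integral operator with frequency $\Lambda$. We decouple it there, and control the resulting pieces by Proposition \ref{prp:plate}.

\subsection{Decoupling away from the characteristic variety}

Let $P$ be the symbol of a frame in a compact family of contact frames. Near a point $(x_0,\xi_0)$ with $|\xi_0|\sim1$ and $P(x_0,\xi_0)\sim1$, and for small $t$, let $\phi$ solve
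\[
\partial_t\phi=-P(x,\partial_x\phi)^{1/2},\qquad\phi(x,0,\xi)=x\cdot\xi .
\]
For $b$ in a bounded set of smooth functions supported near $(x_0,0,\xi_0)$, put
\begin{equation}\label{eq:FIO}
\FIO f(x,t)=(2\pi)^{-d}\int e^{i\phi(x,t,\xi)}\,b(x,t,\xi/\Lambda)\,\hat f(\xi)\di\xi .
\end{equation}
For fixed $(x,t)$, the map $\xi\mapsto\partial_{x,t}\phi$ parametrises a piece of the graph of $-P(x,\cdot)^{1/2}$. This is a cylinder over a round cone. It has exactly $d-2$ nonzero principal curvatures, all of the same sign. This is one fewer than is assumed in \cite{BHS}, so we give the proof of the inequality that we need.

\begin{lem}\label{lem:decoupling}
Let $f=\sum_\nu f_\nu$, where the $\hat f_\nu$ are supported in cones of aperture $O(\Lambda^{-1/2})$ whose axes are separated by $\gtrsim\Lambda^{-1/2}$. Then, for all $\epsilon>0$ and $n\in\NN$,
\[
\|\FIO f\|_p\lesssim\Lambda^{\alpha_p+\epsilon}\Bigl(\sum_\nu\|\FIO f_\nu\|_p^p\Bigr)^{1/p}+\Lambda^{-n}\sum_\nu\|f_\nu\|_2 .
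\]
\end{lem}

\begin{proof}
We start with a model case. Let $\mathcal Q$ be a semidefinite quadratic form on $\RR^{d-1}$ of rank $d-2$, whose nonzero eigenvalues have size comparable to $1$. Divide the $O(m^{-2})$-neighbourhood of the cone
\[
\{\rho(1,v,\mathcal Q(v)):\rho\sim1,\ |v|\lesssim1\}
\]
into boundedly overlapping plates, corresponding to cubes of side $O(1/m)$ in $v$. If the $g_j$ have Fourier supports in these plates, then
\begin{equation}\label{eq:model}
\Bigl\|\sum_jg_j\Bigr\|_p\lesssim m^{2\alpha_p+\epsilon}\Bigl(\sum_j\|g_j\|_p^p\Bigr)^{1/p}.
\end{equation}
Indeed, separating the plates into $O(m)$ slabs in the null direction of $\mathcal Q$ costs $m^{1-2/p}$, by interpolation between $L^2$ and $L^\infty$. Within a slab we freeze the variable dual to that direction. The $\ell^2$ decoupling theorem for the cone in $\RR^d$ \cite[Theorem 1.2]{BD} then applies, with constant $m^{(d-2)/2-d/p+\epsilon}$ for $p\geq2d/(d-2)$. Passing from $\ell^2$ to $\ell^p$ costs $m^{(d-2)(1/2-1/p)}$. The exponents add up to $d-1-2d/p+\epsilon=2\alpha_p+\epsilon$.

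We turn to $\FIO$. After a rotation we can write $\xi=\xi_d(\omega,1)$ and $\phi=\xi_d\varphi(x,t,\omega)$, with $\omega\in\RR^{d-1}$ small. Let $m\sim\Lambda^\epsilon$ be a power of $2$. For a dyadic cube $I\subset\RR^{d-1}$, let $f_I$ be the sum of the $f_\nu$ whose axis lies in $I$. We claim that, if $I$ has side $\gamma\in[m^3\Lambda^{-1/2},m^{-2}]$, then
\begin{equation}\label{eq:step}
\|\FIO f_I\|_p\lesssim m^{2\alpha_p+\epsilon}\Bigl(\sum_{I'}\|\FIO f_{I'}\|_p^p\Bigr)^{1/p}+O(\Lambda^{-\infty})\sum_\nu\|f_\nu\|_2,
\end{equation}
where $I'$ runs over the subcubes of side $\gamma/m$.

Let $\omega_I$ be the centre of $I$. Use $y_0=\varphi(x,t,\omega_I)$, $y=\partial_\omega\varphi(x,t,\omega_I)$ and $t$ as coordinates. Then
\[
\varphi(x,t,\omega_I+\gamma v)=y_0+\gamma\,y\cdot v+\gamma^2E(y_0,y,t,v),
\]
where $E$ is bounded in $C^\infty$. Moreover $\partial_tE=\mathcal Q_{y_0,y,t}(v)+O(\gamma)$, where $\mathcal Q_{y_0,y,t}$ represents the second fundamental form of the cone at $\omega_I$. It is thus a form as in the model case.

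In the variables $Z=(\Lambda y_0,\Lambda\gamma y,\Lambda\gamma^2t)$ we have
\[
\nabla_Z\phi=(\xi_d/\Lambda)\,(1+\gamma^2\partial_{y_0}E,\ v+\gamma\partial_yE,\ \partial_tE).
\]
Each further $Z$-derivative of $\phi$, and each $Z$-derivative of $b$, gains a factor $(\Lambda\gamma^2)^{-1}\leq m^{-6}$. So on a $Z$-ball of radius $m^3$
\[
\nabla_Z\phi=(\xi_d/\Lambda)(1,v,\mathcal Q(v))+O(m^{-2}),
\]
with $\mathcal Q$ frozen at the centre. Multiply $\FIO f_{I'}$ by a smooth bump function adapted to this ball. The Fourier transform of the product is concentrated in the model plate corresponding to $I'$, up to rapidly decreasing errors of size $O(\Lambda^{-\infty})$, because outside that plate each integration by parts gains at least $1/m$. Applying \eqref{eq:model} and summing the $p$th powers over the balls proves \eqref{eq:step}.

Now iterate \eqref{eq:step}, at most $O(1/\epsilon)$ times. At scales above $m^{-2}$ and below $m^3\Lambda^{-1/2}$ use H\"older's inequality, at a cost $m^C$ with $C$ depending only on $d$. The total constant is $O(\Lambda^{\alpha_p+C'\epsilon})$, and $\epsilon$ is arbitrary.
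\end{proof}

\subsection{Proof of Theorem \ref{thm:smoothing}}

We use the splitting \eqref{eq:split}, a covering of $M$ by balls of radius $r_0t$ with bounded overlap, the rescaling of Section \ref{ss:local} and a dyadic decomposition. This reduces the theorem to the estimate
\begin{equation}\label{eq:LS}
\|T_\lambda f\|_{L^p(K_0\times[1,2])}\lesssim_\epsilon\lambda^{\alpha_p+\epsilon}\|f\|_p\qquad(\supp f\subseteq K')
\end{equation}
in the local setting, where $T_\lambda f$ is regarded as a function of $(x,t)$. We decompose $T_\lambda f$ by \eqref{eq:LP}. The kernel of $T_\lambda$ is symmetric, so
\begin{equation}\label{eq:dual}
(\pi_R*T_\lambda f)(y)=\int f\cdot T_\lambda[\pi_R(\cdot-y)]\di\mu .
\end{equation}
The term with $\pi_0$, and the terms covered by Proposition \ref{prp:dyadic}\ref{en:neg}, are therefore harmless. There remain $O(1+\log\lambda)$ values of $R$, and it suffices to prove \eqref{eq:LS} for each of them. We may assume that $\lambda$ is large.

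In case \ref{en:tube} of Proposition \ref{prp:dyadic}, formula \eqref{eq:dual} gives an $L^\infty$ bound $\lambda^{3/4}$. Interpolation with the $L^2$ bound gives $\lambda^{(3/2)(1/2-1/p)}$, and we improve this slightly. The proof of \ref{en:tube} works for any smaller value of $\delta$, as does all of Section \ref{s:packets}, and gives the $L^\infty$ bound $\lambda^{1/2+9d\delta}$. For the rest of this proof we choose $\delta$ so small that $9d\delta\leq\epsilon$. The $L^p$ bound is then $\lambda^{1/2-1/p+\epsilon}$, which suffices by \eqref{eq:range}.

So assume that $\lambda>R^{1/2+\delta}$ and $k>c_0$. Then $\Lambda\geq R^{2\delta}$, and errors of size $O(\Lambda^{-\infty})\|f\|_2$ may be dropped.

\smallskip
\emph{I. Sectors at a fixed time.} Take $\psi^\sharp\in C_c^\infty((1/2,2))$ equal to $1$ near $\supp\psi$, and $\vartheta\in C_c^\infty(U)$ equal to $1$ near $K$. Take a standard partition of unity $\{\chi_\nu\}$ on the unit sphere, adapted to caps of radius $\sim R^{-1/2}$ with $R^{-1/2}$-separated centres $\omega_\nu$. Let $S_\nu$ be the Fourier multiplier operator with symbol $\psi^\sharp(|\xi|/R)\chi_\nu(\xi/|\xi|)$. Let $v$ be the value of $T_\lambda f$ at a time $t_0\in[1,2]$, and put $v_\nu=S_\nu(\vartheta v)$. We claim that
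\begin{equation}\label{eq:sectors}
\Bigl(\sum_\nu\|v_\nu\|_{L^p(K)}^p\Bigr)^{1/p}\lesssim k^{1/2-1/p}\|f\|_p .
\end{equation}

For $p=2$ this is orthogonality. For $p=\infty$, note that the convolution kernel of $S_\nu$ has the form
\[
R^{(d+1)/2}\int e^{i\tau R\,\omega_\nu\cdot x}\,w_\nu(\tau,R^{1/2}x^\perp)\di\tau ,
\]
where $x^\perp$ is the component of $x$ orthogonal to $\omega_\nu$, and the $w_\nu$ are bounded in $\Sz$ and supported where $1/2\leq\tau\leq2$. This kernel decays rapidly at scale $1/R$ in the direction $\omega_\nu$. So we may cut it off smoothly to $|\omega_\nu\cdot x|\lesssim R^{-1/2}$ and $|x|\lesssim R^{-1/4}$. Hence, for $y\in K$ and up to errors that we drop,
\[
v_\nu(y)=R^{(d+1)/2}\int f\cdot T_\lambda\bar u\di\mu
\]
for a packet $u$ at $(y,-\omega_\nu)$. By \eqref{eq:plateL1}, $|v_\nu(y)|\lesssim k^{1/2}\|f\|_\infty$. Interpolation gives \eqref{eq:sectors}.

\smallskip
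\emph{II. Short time intervals.} Rescale around a point of $K_0$ by $\delta_{1/k}$, as in \eqref{eq:rescaled}, and write the time as $t_0+t/k$. The operator $\tilde L=k^{-2}L$ then belongs to a compact family; call its symbol $\tilde P$. The solution $T_\lambda f$ becomes $e^{-it\sqrt{\tilde L}}v$. Let $B\subset B^*$ be concentric balls of small fixed radii in the new coordinates, with $B^*\subseteq K$ and $B$ much smaller than $B^*$.

Take $\eta\in C_c^\infty((0,\infty))$ equal to $1$ on $[1/4,4]$. By Lemma \ref{lem:energy} and \eqref{eq:dual}, we may insert the factor $\eta(P(y,\xi)^{1/2}/\lambda)$ in the integral defining $\pi_R(\cdot-y)$. The old frequency $R(\xi'/k,\xi'')$ corresponds to the new frequency $\Lambda\xi$. So on $B$ the convolution with $\pi_R$ can be replaced by $a(x,D/\Lambda)\vartheta$, where
\[
a(x,\xi)=\psi\bigl(|(\xi'/k,\xi'')|\bigr)\,\eta\bigl(\tilde P(x,\xi)^{1/2}\bigr).
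\]
The factor $g$ has been removed because it equals $1$ up to distances $\sim\Lambda^{-1/2}$ in the new coordinates. On the support of $a$ we have $|\xi|\sim1$ and $\tilde P\sim1$, and $a$ is bounded in $C^\infty$. By a partition of unity we may assume that $a$ has small support in $(x,\xi)$. Choose $a^\sharp$ with small support and equal to $1$ near $\supp a$, such that $\psi^\sharp(|(\xi'/k,\xi'')|)=1$ on $\supp a^\sharp$.

Since $\tilde P\sim1$ there, the WKB construction for $\partial_t^2+\tilde L$ applies for $|t|\leq2c_1$, where $c_1>0$ is a small constant; compare \cite{MMN} and \cite[Chapter 10]{Z}. It gives an operator $\FIO$ as in \eqref{eq:FIO}, with $b(x,0,\xi)=a^\sharp(x,\xi)$ and $(\partial_t^2+\tilde L)\FIO=O(\Lambda^{-n})$ on $L^2$, for any prescribed $n$.

Up to such errors, $\FIO=e^{-it\sqrt{\tilde L}}a^\sharp(x,D/\Lambda)$. Indeed
\[
e^{-it\sqrt{\tilde L}}\bigl(\partial_t+i\sqrt{\tilde L}\bigr)\FIO
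\]
is constant in $t$ up to $O(\Lambda^{-n})$. Its average against a smooth bump function in $t$ is $O(\Lambda^{-\infty})$, by the spectral theorem and integration by parts in $t$, because $\partial_t\phi\leq-c\Lambda$ and $\sqrt{\tilde L}\geq0$. Hence $(\partial_t+i\sqrt{\tilde L})\FIO=O(\Lambda^{-n})$, and Duhamel's formula applies.

The same representation, with the adjoint of $a(x,D/\Lambda)$ as initial datum, shows that its microlocal support stays in the interior of $\{a^\sharp=1\}$ for $|t|\leq c_1$, if $c_1$ is small. For these times, and up to errors that we drop,
\[
a(x,D/\Lambda)\,\vartheta\,e^{-it\sqrt{\tilde L}}v=a(x,D/\Lambda)\,\FIO(\vartheta v)=a(x,D/\Lambda)\sum_\nu\FIO v_\nu .
\]

Because $\xi''$ is one-dimensional, the rescaling multiplies angles by a factor $\sim k$ on the support of $b$. The sectors that contribute thus have aperture and separation $\sim kR^{-1/2}=\Lambda^{-1/2}$, and Lemma \ref{lem:decoupling} applies.

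On a single sector, $\phi$ differs from a linear function of $\xi$ by a term that can be absorbed in the amplitude. The corresponding kernel is concentrated on a plate and satisfies Schur's test, as in \cite{SSS}. Hence $\|\FIO v_\nu\|_p\lesssim\|v_\nu\|_{L^p(B^*)}$. Returning to the original variables, we obtain
\[
\|\pi_R*T_\lambda f\|^p_{L^p(B\times[t_0,t_0+c_1/k])}\lesssim k^{-1}\Lambda^{p(\alpha_p+\epsilon)}\sum_\nu\|v_\nu\|^p_{L^p(B^*)} .
\]

\smallskip
\emph{III. Summation.} The sets $B$ and $B^*$ are comparable to $\dist$-balls of radius $1/k$. So we can cover $K_0$ by sets $B$ in such a way that the $B^*$ have bounded overlap. We also cover $[1,2]$ by $O(k)$ intervals of length $c_1/k$. Summing and using \eqref{eq:sectors}, we get
\[
\|\pi_R*T_\lambda f\|_{L^p(K_0\times[1,2])}\lesssim(\lambda/k)^{\alpha_p+\epsilon}\,k^{1/2-1/p}\|f\|_p .
\]
By \eqref{eq:range} the total power of $k$ is negative. This proves \eqref{eq:LS}, and with it Theorem \ref{thm:smoothing}.\qed

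\begin{thebibliography}{99}

\bibitem{BHS} D. Beltran, J. Hickman and C. D. Sogge, \emph{Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds}, Anal. PDE 13 (2020).

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation Spaces}, Springer, 1976.

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem{CW} R. R. Coifman and G. Weiss, \emph{Extensions of Hardy spaces and their use in analysis}, Bull. Amer. Math. Soc. 83 (1977).

\bibitem{CHT} Y. Colin de Verdi\`ere, L. Hillairet and E. Tr\'elat, \emph{Spectral asymptotics for sub-Riemannian Laplacians, I}, Duke Math. J. 167 (2018).

\bibitem{CR} M. Combescure and D. Robert, \emph{Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow}, Asymptot. Anal. 14 (1997).

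\bibitem{DOS} X. T. Duong, E. M. Ouhabaz and A. Sikora, \emph{Plancherel-type estimates and sharp spectral multipliers}, J. Funct. Anal. 196 (2002).

\bibitem{Ha} G. A. Hagedorn, \emph{Semiclassical quantum mechanics, I}, Comm. Math. Phys. 71 (1980).

\bibitem{JS} D. Jerison and A. S\'anchez-Calle, \emph{Estimates for the heat kernel for a sum of squares of vector fields}, Indiana Univ. Math. J. 35 (1986).

\bibitem{MM} A. Martini and D. M\"uller, \emph{An FIO-based approach to $L^p$-bounds for the wave equation on $2$-step Carnot groups: the case of M\'etivier groups}, arXiv:2406.04315.

\bibitem{MMN} A. Martini, D. M\"uller and S. Nicolussi Golo, \emph{Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type}, J. Eur. Math. Soc. 25 (2023).

\bibitem{MOV} A. Martini, A. Ottazzi and M. Vallarino, \emph{Spectral multipliers for sub-Laplacians on solvable extensions of stratified groups}, J. Anal. Math. 136 (2018).

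\bibitem{MP1} A. Martini and P. Plewa, \emph{A sharp multiplier theorem for solvable extensions of Heisenberg and related groups}, arXiv:2305.03467.

\bibitem{MP2} A. Martini and P. Plewa, \emph{$L^p$-boundedness of Riesz transforms on solvable extensions of Carnot groups}, arXiv:2409.13233.

\bibitem{MV} A. Martini and M. Vallarino, \emph{Riesz transforms on solvable extensions of stratified groups}, arXiv:1804.04510.

\bibitem{Mel} R. Melrose, \emph{Propagation for the wave group of a positive subelliptic second-order differential operator}, in: Hyperbolic Equations and Related Topics, Academic Press, 1986.

\bibitem{Mi} A. Miyachi, \emph{On some estimates for the wave equation in $L^p$ and $H^p$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 27 (1980).

\bibitem{MNSS} D. M\"uller, L. Niedorf, A. Seeger and B. Stovall, \emph{Bochner--Riesz means on the Heisenberg group}, arXiv:2607.02189.

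\bibitem{MSe} D. M\"uller and A. Seeger, \emph{Sharp $L^p$ bounds for the wave equation on groups of Heisenberg type}, Anal. PDE 8 (2015).

\bibitem{MSt} D. M\"uller and E. M. Stein, \emph{$L^p$-estimates for the wave equation on the Heisenberg group}, Rev. Mat. Iberoamericana 15 (1999).

\bibitem{MT} D. M\"uller and C. Thiele, \emph{Wave equation and multiplier estimates on $ax+b$ groups}, Studia Math. 179 (2007).

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields, I}, Acta Math. 155 (1985).

\bibitem{Pe} J. C. Peral, \emph{$L^p$ estimates for the wave equation}, J. Funct. Anal. 36 (1980).

\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007).

\bibitem{RS} L. P. Rothschild and E. M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. 137 (1976).

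\bibitem{SSS} A. Seeger, C. D. Sogge and E. M. Stein, \emph{Regularity properties of Fourier integral operators}, Ann. of Math. 134 (1991).

\bibitem{So} C. D. Sogge, \emph{Propagation of singularities and maximal functions in the plane}, Invent. Math. 104 (1991).

\bibitem{WY} Y. Wang and L. Yan, \emph{Sharp $L^p$-estimates for wave equation on $ax+b$ groups}, arXiv:2506.17531.

\bibitem{Wo} T. Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. 10 (2000).

\bibitem{Z} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
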